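# Hyperbolizability of open 3-manifolds is not a Borel property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Agol asked for a characterization of hyperbolic 3-manifolds with infinitely generated fundamental group. Cremaschi showed that two natural necessary conditions, local hyperbolicity and the absence of divisible elements, are not sufficient. We show that they remain insufficient after adding any Borel necessary condition: hyperbolizability is complete analytic, even among the covers of one closed 3-manifold with locally free fundamental group. We also construct a locally hyperbolic 3-manifold without divisible elements that is not homotopy equivalent to a complete manifold of pinched negative curvature in any dimension.

## 1. Introduction

All 3-manifolds are connected and orientable. A *Kleinian group* is a discrete subgroup of $\mathrm{PSL}_2(\mathbb C)$. A 3-manifold is *hyperbolizable* if it is homeomorphic to $\mathbb H^3/\Gamma$ for a torsion-free Kleinian group $\Gamma$. It is *locally hyperbolic* if every cover with finitely generated fundamental group is hyperbolizable. A group element $g\neq1$ is *divisible* if it is an $n$-th power for infinitely many $n$.

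A hyperbolizable manifold is locally hyperbolic and has no divisible elements in its fundamental group. Agol [DHM, Problem 5.1] asked for a characterization of hyperbolic 3-manifolds with infinitely generated fundamental group, and in particular whether these two conditions suffice.

### Previous results

The strongest results I know of are due to Cremaschi.

* There is a locally hyperbolic 3-manifold without divisible elements that is not hyperbolizable [C1].
* There is one that is not even homotopy equivalent to a hyperbolic 3-manifold [C2].
* Suppose a manifold is exhausted by compact hyperbolizable submanifolds whose boundary components are incompressible and of bounded genus. Then it is hyperbolizable if and only if a certain bordification contains no "doubly peripheral" annulus [C3].

The last result suggests that the general problem might be solved by finding the remaining obstructions. We show that this cannot be done with Borel conditions. Descriptive set theory has recently been applied to the homeomorphism and isometry problems for manifolds [BS, IW]. Here we apply it to the existence of a metric.

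### New results

A *tree* is a nonempty set $T\subset\mathbb N^{<\mathbb N}$ closed under initial segments. It is *ill-founded* if it has an infinite branch, and *well-founded* otherwise. Trees form a compact space $\mathrm{Tr}\subset 2^{\mathbb N^{<\mathbb N}}$. The ill-founded trees form a complete analytic set, which is therefore not Borel [Ke, 27.1]. For a countable group $G$, let $\mathrm{Sub}(G)\subset 2^G$ be the compact space of subgroups.

**Theorem 1.** *There are a closed 3-manifold $W$ and a continuous map $\mathrm{Tr}\to\mathrm{Sub}(\pi_1W)$, $T\mapsto H_T$, whose associated covers $M_T\to W$ have the following properties.*

* *(a) For every $T$, the manifold $M_T$ is locally hyperbolic, and $H_T$ is locally free and has no divisible elements.*
* *(b) If $T$ is ill-founded, then $M_T$ is hyperbolizable.*
* *(c) If $T$ is well-founded, then $H_T$ is not isomorphic to a Kleinian group.*

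Any one well-founded tree recovers the main theorems of [C1] and [C2], now with a locally free fundamental group. The whole family gives the following.

**Corollary 2.**

1. *The subgroups of $\pi_1W$ whose covers are hyperbolizable form a complete analytic set. So do the subgroups isomorphic to Kleinian groups.*
2. *Let $\mathcal B$ be any Borel property of simplicial complexes with vertex set $\mathbb N$ that holds for all triangulations of open hyperbolizable 3-manifolds. Then some triangulated locally hyperbolic 3-manifold without divisible elements satisfies $\mathcal B$ but is not homotopy equivalent to a hyperbolic 3-manifold.*

Borel properties are closed under countable conjunction, countable disjunction and negation. They include every condition obtained from finite combinatorial statements by quantifying over integers, edge loops and finite subcomplexes. In this sense, the characterization Agol asked for does not exist. There is no conflict with [C3], since $M_T$ contains no closed incompressible surface.

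The second theorem removes the restriction to dimension three and constant curvature in [C2].

**Theorem 3.** *There is a Borel assignment $T\mapsto G_T$ of countable locally free groups without divisible elements, each the fundamental group of a locally hyperbolic 3-manifold, such that:*

* *if $T$ is ill-founded, then $G_T$ is isomorphic to a Kleinian group;*
* *if $T$ is well-founded, then $G_T$ is not the fundamental group of a complete Riemannian manifold of pinched negative curvature, of any dimension.*

*In particular, for each $n\ge3$, being isomorphic to a discrete subgroup of $\mathrm{Isom}(\mathbb H^n)$ is a complete analytic property of countable groups.*

### Method

The manifold $M_T$ is an infinite book of $I$-bundles, with a distinguished curve for each node of a forest derived from $T$. We show that a curve can be loxodromic only if the curve of one of its children is loxodromic. A well-founded tree therefore forces all these curves to be parabolic, and one pair of pants makes that impossible. Conversely, an infinite branch gives an order in which the pages can be geometrized one at a time.

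Several ingredients have precedents. Gluing Fuchsian pages is classical; see [CMT]. Lemma 5.3 is a version of Cremaschi's area argument [C1, C2]. Proposition 5.2 is a linear, dimension-independent relative of Thurston's bound for window frames ([T2]; see also [BMNS, Appendix]), and its proof uses Patterson's orbital measures. The chains $z_{s,n}$ below are modelled on the locally free, non-free group of Kurosh, which Maskit realized as a Kleinian group [M2, VIII.E.9].

## 2. Books

Write $S^1=\mathbb R/\mathbb Z$, and let $\mathbb H^2$ be the upper half-plane. We use two kinds of *binding*.

**The ordinary binding.** Put $\tau(\zeta)=\zeta+10$ and $E_j=\tau^j\{|\zeta|\le1\}$ for $j\in\mathbb Z$. Let $D$ be $\mathbb H^2$ minus the interiors of the $E_j$, and set $V=D\times S^1$.

**The twisted binding.** Put $\tau'(\zeta)=100\zeta$, $\sigma(\zeta)=-1/\zeta$ and $E'_j=\tau'^j\{|\zeta-\frac54|\le\frac34\}$. Let $D'$ be $\mathbb H^2$ minus the interiors of all $E'_j$ and $\sigma E'_j$. Set
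$$V'=(D'\times S^1)/\iota,\qquad \iota(\zeta,\theta)=(\sigma\zeta,\theta+\tfrac12).$$

In each case the removed hyperbolic half-planes are at pairwise distance greater than $1$. The boundary components of the binding are the annuli $\partial E_j\times S^1$, respectively $\partial E_j'\times S^1$. We call them *slots*. Identify them with $\mathbb R\times S^1$ using unit-speed parametrizations that are equivariant under $\tau$, respectively $\tau'$. Both bindings have fundamental group $\mathbb Z$. A slot carries a generator in $V$ and the square of a generator in $V'$.

A *page* is a compact oriented sphere $P$ with at least three holes. Its boundary *circles* are positively parametrized by $S^1$. A *book* is a connected 3-manifold made from countably many bindings and page blocks $P\times\mathbb R$, by matching the annuli $c\times\mathbb R$, $c\subset\partial P$, bijectively with the slots and gluing by the given coordinates. The glued annuli are *walls*. Books are orientable, since $\tau$, $\tau'$ and $\iota$ preserve orientation.

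The walls decompose the fundamental group as a graph of groups. Each edge of the Bass–Serre tree joins a page vertex to a binding vertex. Edges at a page vertex correspond to boundary lines of the universal cover of the page. Hence:

$(*)$ *Distinct edges at a page vertex have stabilizers with trivial intersection.*

**Lemma 2.1.** *Suppose a group acts on a bipartite tree, preserving page vertices and binding vertices. If the vertex stabilizers are free and $(*)$ holds, then the group has no divisible elements.*

*Proof.* Let $g=h^n\ne1$. If $g$ fixes no vertex, then $n$ divides its translation length. Otherwise, by $(*)$, the fixed subtree of $g$ either is a single page vertex or contains exactly one binding vertex. Since $h$ commutes with $g$, it fixes that vertex. So $h$ lies in a free group depending only on $g$, and there are only finitely many possible $n$. ∎

## 3. The manifolds $M_T$

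### The base

Fix three kinds of page, with numbered circles. Kind I has three holes, and kinds II and III have five. Call the first circles of kinds I and II *twisted*, and label them by the two elements of $\mathbb Z/2$. Label the other eleven circles by the elements of $\mathbb Z/11$.

The manifolds
$$V/\langle\tau^{11}\rangle\qquad\text{and}\qquad (D'\times S^1)/\langle\iota,\tau'^2\rangle$$
are covered by $V$ and $V'$. Their slots are indexed by $\mathbb Z/11$ and $\mathbb Z/2$. Glue one page block of each kind to them according to the labels, and call the resulting open manifold $Y$.

Call a book *labelled* if:

* its pages are of these three kinds;
* twisted circles are attached to twisted bindings, and the other circles to ordinary bindings;
* each circle occupies a slot whose index is congruent to its label.

A labelled book covers $Y$, block by block. In Section 6 we show that $Y$ covers a closed manifold $W$.

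### The covers

For sequences of equal length, write $p\le q$ if the inequality holds in every coordinate. Given a tree $T$, form the tree
$$T^*=\{q : p\le q\text{ for some }p\in T\}.$$
If $\alpha$ is a branch of $T^*$, then the elements of $T$ lying below initial segments of $\alpha$ form an infinite, finitely branching tree. By König's lemma, $T^*$ is therefore well-founded whenever $T$ is.

Let $S=\{0,1,2\}\times T^*$, a forest of three copies of $T^*$. Denote its roots by $0,1,2$. For $s=(i,q)$, write $sn=(i,q^\frown n)$.

Take bindings $y_s$ and $z_{s,n}$ for $s\in S$ and $n\ge0$. The binding $y_0$ is twisted, and all the others are ordinary. Attach the circles of pages $R$ and $P_{s,n}$ to the following bindings:
$$
\begin{aligned}
R&:\ (y_0,\ y_1,\ y_2),\\
P_{s,n}&:\ (y_s,\ z_{s,n},\ z_{s,n+1},\ z_{s,n+1},\ y_{sn})&&\text{if }sn\in S,\\
P_{s,n}&:\ (y_s,\ z_{s,n},\ z_{s,n+1},\ z_{s,n+1},\ z_{s,n+1})&&\text{if }sn\notin S.
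\end{aligned}
$$
The slots are chosen independently of $T$. On each named binding, reserve a different slot of the correct residue for each circle that is attached to it for some $T$.

Now fill the unused slots. At each one, attach a new page along the circle with the matching label. Attach each remaining circle of that page to its own new binding, at the least nonnegative slot of the correct residue. Repeat with the slots that are now unused. This produces *filler pages* of generations $1,2,\dots$. Every filler page introduces at least one new ordinary binding.

The result is a labelled book $M_T$. A fixed base point in $R$ identifies $\pi_1M_T$ with a subgroup $H_T\le\pi_1Y$. Let $\delta\in H_T$ be a generator of the group of $y_2$, represented by a fixed loop in $R$.

**Lemma 3.1.** *The map $T\mapsto H_T$ is continuous.*

*Proof.* Name each filler block by the slot and circle from which it was created. Represent $g\in\pi_1Y$ by a loop transverse to the walls. Its lift to $M_T$ crosses finitely many walls. What lies across a given wall depends on finitely many membership questions about $T^*$, hence on finitely many about $T$. So for all trees near $T$, the lift passes through the same named blocks and ends at the same point. Thus the condition $g\in H_T$ is locally constant in $T$. ∎

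By van Kampen's theorem, $H_T=\pi_1K$ for the following 2-complex $K$. Each binding contributes a vertex and a loop. Each page contributes a vertex, an edge $e_c$ to the appropriate binding vertex for each circle $c$, and a 2-cell attached along $\prod_c e_cb_ce_c^{-1}$. Here $b_c$ is the binding loop, or its square if the binding is twisted.

**Lemma 3.2.** *The group $H_T$ is an increasing union of finitely generated free groups, each having $\delta$ as a basis element.*

*Proof.* Let $\mathcal P$ be a finite nonempty set of pages. We claim that some ordinary binding other than $y_2$ carries exactly one circle from $\mathcal P$.

* If $\mathcal P$ contains filler pages, use a new ordinary binding of one of latest generation.
* Otherwise, if $\mathcal P$ contains pages $P_{s,n}$, choose one with $n$ least and use $z_{s,n}$.
* Otherwise $\mathcal P=\{R\}$, and we use $y_1$.

The corresponding 2-cell collapses from that loop. By induction, the union of the closed 2-cells of $\mathcal P$ collapses to a graph, and the loop $y_2$ is never removed. Apply this to an exhaustion by finite connected subgraphs of groups containing $R$. Their fundamental groups inject into $H_T$. ∎

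## 4. Ill-founded trees give hyperbolic manifolds

Given a set $\mathcal C$ of bindings, call a page *cusped* if all its circles are attached to $\mathcal C$.

**Lemma 4.1.** *If $T$ is ill-founded, there are a set $\mathcal C$ of ordinary bindings, with $y_2\notin\mathcal C$, and a well-ordering of the non-cusped pages, such that each non-cusped page has a **fresh** circle. This means a circle attached to an ordinary binding outside $\mathcal C\cup\{y_2\}$ that carries no other circle of this page and no circle of an earlier page.*

*Proof.* Let $\beta$ be a branch of $T$. Call $s=(i,q)$ *good* if $q(k)\ge\beta(k)$ for all $k<|q|$. Good nodes belong to $S$, and the roots are good. If $s$ is good, then $sn$ is good exactly when $n\ge N_s:=\beta(|q|)$. If $s$ is not good, then no $sn$ is good.

Let $\mathcal C$ consist of all $y_s$ and $z_{s,n}$ with $s$ not good, together with all $z_{s,n}$ with $s$ good and $n\ge N_s$. The cusped pages are then the $P_{s,n}$ with $s$ not good.

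Put $R$ first, with its fresh circle on $y_1$. Next well-order the good nodes so that shorter nodes come first. For each good $s$ in turn, list
$$P_{s,N_s-1},\ P_{s,N_s-2},\ \dots,\ P_{s,0},\ P_{s,N_s},\ P_{s,N_s+1},\ \dots$$
For $n<N_s$, the circle of $P_{s,n}$ on $z_{s,n}$ is fresh. For $n\ge N_s$, its circle on $y_{sn}$ is fresh. Finally, list the filler pages by generation. Each has a fresh circle on one of its new ordinary bindings. ∎

### Metrics on bindings

Let $f:\mathbb H^2\to(0,\infty)$ be either $1/\operatorname{Im}\zeta$, or $\ell\cosh d(\zeta,o)$ for some $\ell>0$ and $o\in\mathbb H^2$. Then
$$g_{\mathbb H^2}+f^2d\theta^2$$
is a complete hyperbolic metric on $\mathbb H^2\times S^1$. It is the quotient of $\mathbb H^3$ by a parabolic or by a pure translation. We allow all these metrics on $V$. On $V'$ we use $f=\cosh d(\zeta,i)$, for which $\iota$ is an isometry.

Fix a slot, with half-plane $E$. Take the geodesic perpendicular to $\partial E$ through $\infty$ or $o$, according to the form of $f$. Use Fermi coordinates $(r,t)$, with $r$ measured along this geodesic and $E=\{r\ge0\}$. Then $f=\varphi(r)\cosh t$, and the metric is
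$$dt^2+\cosh^2t\,\big(dr^2+\varphi(r)^2d\theta^2\big),\tag{1}$$
where $\varphi(r)=e^r$ or $\varphi(r)=\ell\cosh(r-a)$. Call $\varphi$ the *profile* of the slot. Choose the sign of $t$ so that it differs from the original slot coordinate by a constant.

On $V$, the choice $f=1/\operatorname{Im}\zeta$ gives every slot the profile $e^r$. Also, **any one slot of $V$ can be given any profile $\ell\cosh(r-a)$**, by placing $o$ at signed distance $a$ from $\partial E$. The point $o$ is allowed to lie inside $E$.

### Metrics on pages

Let $A_\varphi$ be the complete hyperbolic annulus $(\mathbb R\times S^1,\ dr^2+\varphi^2d\theta^2)$. A hyperbolic metric on a page *has profile $\varphi$* at a circle if a collar of that circle is isometric to $[0,\varepsilon)\times S^1\subset A_\varphi$, respecting the parametrization.

**Lemma 4.2.** *Let $P$ be a page with circles $c_0,\dots,c_k$.*

1. *There is a hyperbolic metric on $P$ with all profiles $e^r$.*
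2. *Given profiles $\varphi_1,\dots,\varphi_k$, there is a hyperbolic metric on $P$ with these profiles at $c_1,\dots,c_k$, and with some profile $\ell\cosh(r-a)$ at $c_0$.*

*In both cases, distinct circles can be taken to be at distance at least $1$.*

*Proof.* For (1), take a complete finite-area punctured sphere and truncate it along the horocycles of length $1$. The cusp neighbourhoods bounded by horocycles of length $2$ have disjoint embedded interiors. So the circles are at distance at least $2\log2>1$.

For (2), note that the flaring end $\{r>1\}$ of $A_{\varphi_j}$ contains an embedded closed half-plane. Remove its interior. Also remove from $\mathbb H^2$ the interiors of $k$ half-planes at positive distance from one another. Glue the $k$ cut annuli to this region along the boundary geodesics.

We obtain a complete hyperbolic sphere with $k+1$ ends. Of these, $k$ are the ends $\{r\le0\}$ of the annuli. The last has infinite area, so it is a funnel, with core geodesic of some length $\ell$. Remove the sets $\{r<0\}$. Then remove the part of the last funnel at distance greater than $a$ from its core, with $a$ so large that this part is at distance at least $1$ from those sets. The new boundary circle has profile $\ell\cosh(r-a)$.

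In each case, identify the resulting compact surface with $P$ by an orientation-preserving diffeomorphism that matches the circles at constant speed. ∎

**Proposition 4.3.** *If $T$ is ill-founded, then $M_T$ is hyperbolizable.*

*Proof.* Use Lemma 4.1. Give the bindings in $\mathcal C$ the metric with $f=1/\operatorname{Im}\zeta$, and give the cusped pages the metrics of Lemma 4.2(1). Treat the other pages by transfinite recursion. At a page $P$:

1. Give any allowed metric to each binding that carries a non-fresh circle of $P$ and has no metric yet.
2. Use Lemma 4.2(2) to give $P$ a metric whose profiles at the non-fresh circles match those of their slots.
3. The binding of the fresh circle is ordinary and has no metric yet. Give it a metric for which the relevant slot has the profile just obtained at the fresh circle.

At the end, every circle has the same profile as its slot.

Give each page block the hyperbolic metric $dt^2+\cosh^2t\,g_P$. Here $t$ is the $\mathbb R$-coordinate shifted by a smooth function on $P$. We choose this function constant near each circle, so that $t$ agrees with the Fermi coordinate of the slot. Near each wall, the binding and the page block are then the two sides $r\le0$ and $r\ge0$ of (1). So we have a hyperbolic metric on $M_T$.

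For completeness, it suffices to show that a path $\alpha:[0,1)\to M_T$ of length less than $1$ stays in a compact set. Distinct boundary components of any block are at distance at least $1$. Hence $\alpha$ meets at most one wall, and we may regard it as a path in one page block and one binding glued along a single wall.

Define a function on this union. On the page block it is $|t|$. On the binding it is the distance, in $\mathbb H^2$ or $\mathbb H^2/\sigma$, from the point $r=t=0$. The two definitions agree on the wall; in the twisted case this uses that $\sigma$ preserves the line $t=0$. The function is proper and 1-Lipschitz, so $\alpha$ stays in a compact set. ∎

## 5. The obstruction

In this section $X$ is a complete simply connected Riemannian manifold, of any dimension, with curvature bounded below and at most $-1$. Let $G$ be the fundamental group of a book, acting on $X$ freely and properly discontinuously by isometries.

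We use two standard facts. The stabilizer in $G$ of a point at infinity is virtually nilpotent [Bo]. By volume comparison, there is $\kappa>0$ such that $\sum_{g\in G}e^{-\kappa d(x,go)}<\infty$ for all $x,o\in X$.

For a circle $c$, let $\ell(c)$ be the translation length of the corresponding element. It is zero exactly when that element is parabolic. All circles attached to a binding $b$ have the same length, which we denote by $\ell(b)$.

### Pleated pages

**Lemma 5.1.** *Let $P$ be a page, and let $\Sigma$ be $P$ with its parabolic circles deleted. Then $\Sigma$ has a complete finite-area hyperbolic metric with geodesic boundary, in which each remaining circle $c$ has length $\ell(c)$. Moreover, there is a $\pi_1P$-equivariant 1-Lipschitz map $\Phi:\widetilde\Sigma\to X$ taking each boundary line isometrically onto the axis of its stabilizer.*

*Proof.* This is Thurston's spinning construction. Choose an ideal triangulation of the interior of $P$ and lift it. Equivariantly assign to each ideal vertex a point of $\partial X$ fixed by its stabilizer. Distinct vertices receive distinct points, because their stabilizers generate a non-abelian free group. Map each edge to the corresponding geodesic.

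Each resulting ideal triangle in $X$ is spanned by a 1-Lipschitz map from an ideal triangle of $\mathbb H^2$ that is isometric on the sides. For $X=\mathbb H^n$, use the totally geodesic triangle. In general, Reshetnyak's majorization theorem [Re] gives such a map from the comparison triangle of any finite triangle, and we pass to a limit by Arzelà–Ascoli. Choose these maps equivariantly, and glue the triangles so that the maps agree. This gives a hyperbolic metric on the interior of $P$ and an equivariant 1-Lipschitz map from its universal cover to $X$.

Take points on two sides of a triangle that lie on one horocycle about their common vertex. The rays from them to that vertex converge to each other, so their images do too. The two image points therefore lie on one horosphere.

It follows that a horocyclic path going once around $c$ returns shifted by the amount by which $c$ changes the Busemann function of its chosen fixed point. That amount is $\pm\ell(c)$. By [T1, §3.4], the metric completion has a cusp at $c$ if $\ell(c)=0$, and a boundary geodesic of length $\ell(c)$ otherwise.

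The map extends to the completion. Points in the image of a boundary line are moved at most $\ell(c)$ by the generator of its stabilizer, so they lie on its axis. Equivariance and the Lipschitz bound then force unit speed. ∎

We also need Santaló's formula. On the inward unit vectors along $\partial\Sigma$, put the measure
$$d\nu=\tfrac12\cos\psi\,d\psi\,ds,$$
where $\psi$ is the angle to the normal. It projects to arclength on $\partial\Sigma$. Let $\lambda(\xi)$ be the time at which the geodesic with initial vector $\xi$ next meets $\partial\Sigma$. These geodesics sweep out Liouville measure $2\int\lambda\,d\nu$, and the total Liouville measure is $2\pi\operatorname{Area}(\Sigma)$. Therefore
$$\int\lambda\,d\nu\le2\pi^2|\chi(P)|.\tag{2}$$
In particular, almost every $\xi$ determines a finite *chord*. Reversal of chords preserves $\nu$, and a lifted chord joins two distinct boundary lines of $\widetilde\Sigma$.

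### A length inequality

**Proposition 5.2.** *Let $\mathcal P$ be a finite set of pages. Let $\operatorname{val}(b)$ be the number of their circles attached to the binding $b$. With $C=4\pi^2\kappa$,*
$$\sum_{b:\ \operatorname{val}(b)\ge1}(\operatorname{val}(b)-2)\,\ell(b)\ \le\ C\sum_{P\in\mathcal P}|\chi(P)|.$$

*Proof.* Fix $o\in X$ and a vertex $v_0$ of the Bass–Serre tree. For $x\in X$, define a probability measure on the vertices by
$$\mu_x(U)=\frac{\sum_{g:\ gv_0\in U}e^{-\kappa d(x,go)}}{\sum_g e^{-\kappa d(x,go)}}.$$
Then $\mu_{gx}(gU)=\mu_x(U)$, and
$$\mu_{x'}(U)\ge e^{-2\kappa d(x,x')}\mu_x(U)\ge\mu_x(U)-2\kappa\, d(x,x').$$

For an edge $e$, let $U_e$ be the set of vertices on the page side of $e$, and put $u_e(x)=\mu_x(U_e)$. This function is $2\kappa$-Lipschitz and invariant under the stabilizer of $e$. We have two inequalities.

* The sets $U_e$ for the edges at a binding vertex are disjoint, so $\sum_e u_e\le1$ over those edges.
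* For distinct edges $e,e'$ at a page vertex, $U_e\cup U_{e'}$ contains every vertex, so $u_e+u_{e'}\ge1$.

For a loxodromic circle $c$, choose an edge $e$ above it. Let $m(c)$ be the integral of $u_e$ over a segment of length $\ell(c)$ on the axis of the stabilizer of $e$. This is independent of the choices. For a parabolic circle, put $m(c)=0$.

All edges at a binding vertex have the same stabilizer. So the first inequality gives
$$\sum_{c\text{ attached to }b}m(c)\le\ell(b).\tag{3}$$

Now apply Lemma 5.1 to a page $P$. Suppose a lifted chord of length $\lambda$ joins a point $x$ on the boundary line of $e$ to a point $x'$ on the boundary line of $e'$. The second inequality and the Lipschitz bounds give
$$u_e(\Phi x)+u_{e'}(\Phi x')\ge1-2\kappa\lambda.$$
Integrate against $\nu$. By invariance under reversal and by (2),
$$2\sum_{c\subset\partial P}m(c)\ \ge\ \sum_{c\subset\partial P}\ell(c)-C|\chi(P)|.$$
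Sum over $P\in\mathcal P$ and apply (3). ∎

### Forcing parabolics

**Lemma 5.3.** *Suppose infinitely many pages are attached to a binding $b$, and that their Euler characteristics and the lengths of all their circles are uniformly bounded. Then $\ell(b)=0$.*

*Proof.* Suppose $\ell(b)>0$. Fix a vertex $\tilde b$ above $b$, and let $A$ be the axis of its stabilizer. Choose vertices $v_n$ above the given pages, joined to $\tilde b$ by edges $e_n$.

By (2), the $n$-th page has a chord of length at most $2\pi^2|\chi|/\ell(b)$ starting on the circle below $e_n$. Lift it to run from the line of $e_n$ to the line of another edge $e_n'$ at $v_n$. Let $g_n$ generate the stabilizer of $e_n'$. Its translation length is uniformly bounded, and its axis passes uniformly close to $A$. After translating $v_n$ by the stabilizer of $\tilde b$, we may assume that all $g_n$ move one fixed point of $A$ a uniformly bounded distance.

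The element $g_n$ fixes $v_n$, and by $(*)$ it does not fix $\tilde b$. Since $\tilde b$ lies between $v_n$ and $v_m$, it does not fix $v_m$ for $m\ne n$. So the $g_n$ are distinct. This contradicts proper discontinuity. ∎

**Proposition 5.4.** *If $T$ is well-founded and $G=H_T$, then $\ell(y_s)=0$ for every $s\in S$.*

*Proof.* The forest $S$ is well-founded. By induction, we may assume that $\ell(y_{sn})=0$ for all children $sn\in S$.

Apply Proposition 5.2 to $P_{s,0},\dots,P_{s,m-1}$, where $m\ge2$. The binding $z_{s,0}$ has valence $1$. The bindings $z_{s,1},\dots,z_{s,m-1}$ have valence at least $3$. The bindings $z_{s,m}$ and $y_s$ have valence at least $2$. The children contribute zero. Hence
$$\sum_{n=1}^{m-1}\ell(z_{s,n})\le\ell(z_{s,0})+3Cm.$$
This holds for every $m$, so infinitely many $n$ satisfy
$$\ell(z_{s,n})+\ell(z_{s,n+1})\le6C+1.$$
For these $n$, all circles of $P_{s,n}$ have length at most $\max\{\ell(y_s),\,6C+1\}$. Lemma 5.3 gives $\ell(y_s)=0$. ∎

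## 6. Proofs of Theorem 1 and Corollary 2

**Part (b)** is Proposition 4.3.

**Part (a).** By Lemmas 2.1 and 3.2, $H_T$ is locally free and has no divisible elements. Let $J\le H_T$ be finitely generated. By Lemma 3.1, $J\le H_{T'}$ for all $T'$ near $T$. We can choose such a $T'$ ill-founded, by adding to $T$ the branch $(N,0,0,\dots)$ with $N$ large. The cover of $Y$ corresponding to $J$ then covers the hyperbolizable manifold $M_{T'}$. So it is hyperbolizable, and $M_T$ is locally hyperbolic.

**Part (c).** Suppose $T$ is well-founded and $H_T$ is a Kleinian group. It is torsion-free, so Section 5 applies with $X=\mathbb H^3$. Write
$$\pi_1R=\langle g_0,g_1,g_2\mid g_0g_1g_2=1\rangle.$$
By Proposition 5.4, all three $g_j$ are parabolic. Since $y_0$ is twisted, $g_0=h^2$ for some $h\in H_T$, which is also parabolic. The elements $h$ and $g_1$ do not commute, so after conjugation
$$h=\pm\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad g_1=\pm\begin{pmatrix}1&0\\ \omega&1\end{pmatrix},\qquad\omega\ne0.$$
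Since $h^2g_1$ is parabolic, $2+2\omega=\pm2$, so $\omega=-2$. Then $hg_1$ has trace zero and hence order two. This is a contradiction.

**The closed manifold.** It remains to show that $Y$ covers a closed manifold $W$. We then regard $H_T$ as a subgroup of $\pi_1W$.

The manifold $Y$ is the interior of a compact manifold $\overline Y$. Its page blocks are $P\times[-\infty,\infty]$. Its binding blocks are $T^2\times I$ and the orientable twisted $I$-bundle over the Klein bottle. It is irreducible, since by (b) the universal cover of $Y$ is $\mathbb R^3$.

We claim that $\partial\overline Y$ is incompressible. Otherwise, choose a compressing disc meeting the walls minimally. The usual surgeries remove circles of intersection and arcs that are inessential in the walls. If any arc remains, an outermost one cuts off a disc in a block whose boundary crosses the walls exactly once. This is impossible in a page block, where the walls separate the top from the bottom. In a binding block it would give an essential curve bounding a disc on an incompressible torus, which is also impossible. So the disc lies in one block and misses the walls. But each component of the boundary of a block, minus the walls, is $\pi_1$-injective in the block. This proves the claim.

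Let $W$ be the double of $\overline Y$. It is closed and irreducible, and $\pi_1\overline Y$ injects into $\pi_1W$. Simon's conjecture, now a theorem (see [Ca]), states that a cover of a compact irreducible 3-manifold with finitely generated fundamental group has tame interior. So the cover of $W$ corresponding to $\pi_1\overline Y$ is tame. It has $\overline Y$ as a compact core with incompressible boundary. By Waldhausen's cobordism theorem [Wa], used exactly as in [C1], this cover is homeomorphic to $Y$. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** (1) The cover corresponding to $H$ is hyperbolizable if and only if some homeomorphism $\widetilde W\to\mathbb H^3$ conjugates every element of $H$ to an isometry. The group $H$ is isomorphic to a Kleinian group if and only if some map $\pi_1W\to\mathrm{PSL}_2(\mathbb C)$ restricts to a discrete faithful representation of $H$. Each condition is the projection of a Borel condition along a Polish space, so both sets are analytic. Theorem 1 continuously reduces the set of ill-founded trees to each of them.

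(2) Lift a triangulation of $W$ to $M_T$. Number its vertices in order of first appearance in a fixed enumeration of the vertices of $\widetilde W$. The resulting complex is a Borel function of $T$. The set of trees for which it satisfies $\mathcal B$ is thus Borel, and by (b) it contains all ill-founded trees. It must therefore contain a well-founded tree. Apply (a) and (c) to that tree. ∎

## 7. All dimensions

**Proposition 7.1.** *Every countable locally free group is the fundamental group of a locally hyperbolic 3-manifold.*

*Proof.* Write the group as an increasing union of finitely generated free groups $F_j$. Let $B_j$ be a handlebody with fundamental group $F_j$.

Finitely generated subgroups of Schottky groups are Schottky [M1]. So the $F_j$-cover of $\operatorname{int}B_{j+1}$ is an open handlebody. Choose a spine of it in general position. The covering projection then embeds the spine, and hence a small regular neighbourhood of it. Every automorphism of $F_j$ is induced by a homeomorphism of $B_j$. We therefore obtain an embedding $B_j\subset\operatorname{int}B_{j+1}$ inducing the given inclusion, such that the $F_j$-cover of $\operatorname{int}B_{j+1}$ is $B_j$ with an open collar attached.

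The manifold $M=\bigcup_jB_j$ has the required fundamental group. It suffices to show that its $F_i$-cover is homeomorphic to $\operatorname{int}B_i$ for each $i$.

This cover is an increasing union $O=\bigcup_{j\ge i}O_j$, where $O_j$ is the $F_i$-cover of $\operatorname{int}B_j$. Stretch a thin inner collar of $B_j$ over the attached collar, and lift this map. This gives a homeomorphism $h_j:O_j\to O_{j+1}$ that is the identity on any prescribed compact set.

Choose increasing compact sets $Z_j$ exhausting $O_i$, and increasing compact sets $Z_j'\subset O_j$ exhausting $O$. Inductively put $\Psi_j=h_{j-1}\cdots h_i$, and choose $h_j$ to be the identity on $\Psi_j(Z_j)\cup Z_j'$. The maps $\Psi_j$ stabilize on every compact set. Their limit is an injective local homeomorphism $O_i\to O$ whose image contains every $Z_j'$. Hence $O\cong O_i=\operatorname{int}B_i$. ∎

**Proof of Theorem 3.** Let $F$ be free of rank two. Let $\langle w_1\rangle,\langle w_2\rangle,\dots$ represent its conjugacy classes of maximal cyclic subgroups. Take copies $H_T^{(k)}$ of $H_T$, and form the amalgam
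$$G_T=\big\langle F,\ H_T^{(1)},\ H_T^{(2)},\dots\ \big|\ \delta^{(k)}=w_k\text{ for all }k\big\rangle.$$
This group can be presented on a fixed countable set. Use generators of $F$ and symbols $(k,g)$ for $g\in\pi_1Y$, and kill the symbols with $g\notin H_T$. By Lemma 3.1 the relators depend continuously on $T$, so their normal closure is a Borel function of $T$.

*Properties for every $T$.* By Lemma 3.2, any finite subset of $G_T$ lies in an amalgam of $F$ with finitely many free groups along basis elements of those groups. Such an amalgam is free, so $G_T$ is locally free. By Proposition 7.1, it is the fundamental group of a locally hyperbolic 3-manifold.

Join the graphs of groups of the $H_T^{(k)}$ by adding $F$ as one more page vertex, adjacent to each copy of $y_2$. Maximal cyclic subgroups of $F$ are self-normalizing, and distinct ones intersect trivially. So $(*)$ still holds. By Lemma 2.1, $G_T$ has no divisible elements.

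*The ill-founded case.* Use Lemma 4.1 and the complex $K$ of Section 3. Let $K_0$ be obtained from $K$ by deleting the open 2-cells of the non-cusped pages and the open loop edges of their fresh bindings.

Restore these pairs of cells in the given well-order. Each 2-cell runs once over its fresh loop, and otherwise only over cells already present. So each step is an elementary expansion. Taking direct limits at limit stages, we get $\pi_1K_0\cong H_T$.

The loop $y_2$ lies in $K_0$ but in none of its 2-cells. Hence $H_T=\langle\delta\rangle*L$ for some group $L$, and
$$G_T\cong F*L*L*\cdots.$$
The group $L$ is nontrivial and torsion-free, so $F$ embeds in $L*L$. Thus $G_T$ embeds in the free product of the conjugates $\delta^nL\delta^{-n}$, $n\in\mathbb Z$. This is a subgroup of $H_T$, which is Kleinian by Theorem 1(b).

*The well-founded case.* Suppose $G_T$ is the fundamental group of a complete manifold of pinched negative curvature. After rescaling, it acts on a space $X$ as in Section 5. Proposition 5.4, applied to $H_T^{(k)}$, shows that $w_k$ is parabolic. So every nontrivial element of $F$ is parabolic.

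Two free generators $a,b$ of $F$ have distinct fixed points at infinity, since point stabilizers are virtually nilpotent. By ping-pong, $a^nb^n$ is loxodromic for large $n$. This is a contradiction.

Finally, having a discrete faithful representation in $\mathrm{Isom}(\mathbb H^n)$ is an analytic condition, as in Corollary 2. For $n\ge3$, the torsion-free group $G_T$ satisfies it exactly when $T$ is ill-founded. ∎

## References

[BS] J. Bergfalk and I. B. Smythe, *Manifold classification from the descriptive viewpoint*, arXiv:2512.24996.

[Bo] B. H. Bowditch, *Discrete parabolic groups*, J. Differential Geom. 38 (1993); *Geometrical finiteness with variable negative curvature*, Duke Math. J. 77 (1995).

[BMNS] J. Brock, Y. Minsky, H. Namazi and J. Souto, *Bounded combinatorics and uniform models for hyperbolic 3-manifolds*, J. Topol. 9 (2016).

[Ca] R. D. Canary, *Marden's Tameness Conjecture: history and applications*, in Geometry, Analysis and Topology of Discrete Groups, Adv. Lect. Math. 6 (2008).

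[CMT] R. D. Canary, Y. N. Minsky and E. C. Taylor, *Spectral theory, Hausdorff dimension and the topology of hyperbolic 3-manifolds*, J. Geom. Anal. 9 (1999).

[C1] T. Cremaschi, *A locally hyperbolic 3-manifold that is not hyperbolic*, Proc. Amer. Math. Soc. 146 (2018), 5475–5483.

[C2] T. Cremaschi, *A locally hyperbolic 3-manifold that is not homotopy equivalent to any hyperbolic 3-manifold*, Conform. Geom. Dyn. 24 (2020); arXiv:1812.03840.

[C3] T. Cremaschi, *Hyperbolization of infinite-type 3-manifolds*, arXiv:1904.11359.

[DHM] K. Delp, D. Hoffoss and J. F. Manning (eds.), *Problems in groups, geometry, and three-manifolds*, arXiv:1512.04620.

[IW] M. Iannella and V. Weinstein, *Borel classification of simplicial complexes and non-compact 2- and 3-manifolds*, arXiv:2608.16400.

[Ke] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[M1] B. Maskit, *A characterization of Schottky groups*, J. Analyse Math. 19 (1967).

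[M2] B. Maskit, *Kleinian Groups*, Springer, 1988.

[Re] Yu. G. Reshetnyak, *Inextensible mappings in a space of curvature no greater than K*, Siberian Math. J. 9 (1968).

[T1] W. P. Thurston, *Three-Dimensional Geometry and Topology*, Vol. 1, Princeton University Press, 1997.

[T2] W. P. Thurston, *Hyperbolic structures on 3-manifolds, III*, arXiv:math/9801058.

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
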